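\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\cC{\mathcal{C}}
\newcommand\cS{\mathcal{S}}
\newcommand\Cst{\mathcal{C}_{\mathrm{st}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\divi}{div}

\begin{document}
\title{On the second Chern numbers of log surfaces}
\author{Claude}
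\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J29; Secondary 14J17, 14E30}
\keywords{log canonical surfaces, orbifold Euler number, ascending chain condition, boundedness}

\begin{abstract}
We show that the orbifold Euler numbers of log canonical surfaces with ample canonical class satisfy the ascending chain condition in every bounded interval, and that their accumulation points are rational. The log terminal surfaces with ample canonical class and a given orbifold Euler number form a bounded family. The same holds for pairs with coefficients in a finite set of standard coefficients. When all standard coefficients are allowed, we prove that the Chern numbers $(c_1^2,c_2)$ form a closed subset of the plane.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Cst=\{1-\frac1m\mid m\in\NN\}\cup\{1\}$ be the set of standard coefficients. For $\cC\subset\Cst$, denote by $\cS(\cC)$ the class of complex projective log canonical surfaces $(X,B)$ such that $K_X+B$ is ample and the nonzero coefficients of $B$ lie in $\cC$.

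Near a klt point $x$, such a pair is the quotient of $\CC^2$ by a finite group $G_x$, with $B$ as the branch divisor. Put $e(x)=1/|G_x|$ at the klt points and $e(x)=0$ at the others. The two Chern numbers of $(X,B)$ are the volume and the orbifold Euler number:
\[
c_1^2(X,B)=(K_X+B)^2,\qquad c_2(X,B)=\int_X e\,d\chi .
\]
Here the integral is taken with respect to the topological Euler characteristic. For example, if $X$ is klt and $B=0$, then
\[
c_2(X)=\chi(X)-\sum_{x\in \operatorname{Sing}X}\Big(1-\frac1{|G_x|}\Big).
\]
Both numbers are rational, and they satisfy the Bogomolov--Miyaoka--Yau inequality $c_1^2\le 3c_2$ \cite{KNS,Meg,Lan}.

Much is known about the values of $c_1^2$, whose study was proposed by Koll\'ar \cite{Kol94}. Alexeev \cite{Ale94} proved that they satisfy the descending chain condition and that each of them is taken on a bounded family. They do accumulate \cite{Bla,Kol08}. Alexeev and Liu \cite{AL} identified the accumulation points as volumes of log canonical pairs, and so proved that they are rational. See \cite{LS} and the references there for recent results.

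We consider the same three questions for $c_2$. Does the set
\[
\EE(\cC)=\{c_2(X,B)\mid (X,B)\in\cS(\cC)\}
\]
satisfy a chain condition? What are its accumulation points? Does $c_2$ bound the surface? To our knowledge, these were open even for $B=0$. Our first main result answers them. The chain condition turns out to be opposite to the one for volumes.

\begin{thm}\label{thm:main}
Let $\cC\subset\Cst$ be a finite set, possibly empty.
\begin{enumerate}
\item $\EE(\cC)$ contains no bounded strictly increasing sequence.
\item Every accumulation point of $\EE(\cC)$ belongs to $\EE(\cC\cup\{1\})$. In particular, it is rational.
\item For every $c\in\QQ$, the klt pairs in $\cS(\cC)$ with $c_2=c$ form a bounded family.
\end{enumerate}
\end{thm}

\begin{rmk}
The examples in Section~\ref{sec:ex} show that $\EE(\emptyset)$ does not satisfy the descending chain condition, that (i) fails for $\cC=\Cst$, and that (iii) fails for log canonical pairs.
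\end{rmk}

Our second main result allows all standard coefficients, and concerns the two Chern numbers together.

\begin{thm}\label{thm:closed}
For every $v>0$, the set
\[
\{(c_1^2(X,B),\,c_2(X,B))\mid (X,B)\in\cS(\Cst),\ c_1^2(X,B)\le v\}\subset\RR^2
\]
is compact.
\end{thm}

Both theorems follow from a description of the sequences of bounded volume.

\begin{thm}\label{thm:limit}
Let $\cC\subset\Cst$, and let $(X_s,B_s)\in\cS(\cC)$ be a sequence with bounded $c_1^2$. After passing to a subsequence, there are pairs $(Y_s,\Delta_s)\in\cS(\cC\cup\{1\})$, which belong to a bounded family and have Chern numbers $(v_\infty,e_\infty)$ independent of $s$, such that:
\begin{enumerate}
\item The klt locus of $(Y_s,\Delta_s)$ is isomorphic, as a pair, to a Zariski open subset of $(X_s,B_s)$.
\item One has $c_1^2(X_s,B_s)\to v_\infty$ and $c_2(X_s,B_s)\to e_\infty$.
\item If $\cC$ is finite, then $c_2(X_s,B_s)\ge e_\infty$. The inequality is strict whenever $(X_s,B_s)$ is klt and not isomorphic to $(Y_s,\Delta_s)$.
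\end{enumerate}
\end{thm}

Thus $X_s$ is obtained by filling in the ends of an open orbifold from a bounded family. This is analogous to the J{\o}rgensen--Thurston description of hyperbolic $3$-manifolds of bounded volume \cite[Chapters~5 and~6]{Thu}. One consequence is a stability property of the equality $c_1^2=3c_2$.

\begin{cor}\label{cor:ball}
For every $v>0$ there is an $\epsilon>0$ with the following property. If $(X,B)\in\cS(\Cst)$ has $c_1^2\le v$ and $3c_2-c_1^2<\epsilon$, then some Zariski open subset of $(X,B)$ is isomorphic, as an orbifold, to the quotient of the unit ball in $\CC^2$ by a lattice.
\end{cor}

The idea of realizing a limit of volumes on a surface built from a bounded birational model is due to Alexeev and Liu \cite[Section~4]{AL}, who build on \cite{Ale94,AM}. In Section~\ref{sec:limit} we give a version of it in terms of log canonical rings, using the reduction to toroidal valuations from \cite{Ale94,HMX13}. This yields the open embedding in Theorem~\ref{thm:limit}(i).

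The main point is to control $c_2$, which is done in Section~\ref{sec:fill}. The difficulty is that a bound on the volume does not bound the number of singular points. We show that all but boundedly many of them correspond to edges of convex lattice polygons, and we estimate their total contribution by counting these edges. The remaining new points have large local groups because their log discrepancies have large denominators. The proofs are completed in Section~\ref{sec:proofs}. They use subsequences, and give no effective bounds.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$ and use the terminology of \cite{KM}. The log discrepancy of a prime divisor $E$ over $(X,B)$ is denoted by $A_X(E)$; the boundary will always be clear from the context. For $w=(w_1,w_2)\in\RR^2_{\ge0}$ we put $|w|=w_1+w_2$. Vectors are compared coordinatewise.

The function $e$ is constructible. At a smooth point of $X$ where $\supp B$ is smooth with coefficient $1-\frac1m$, it equals $\frac1m$. We need two more local facts.

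\begin{lem}\label{lem:local}
Let $x$ be a klt point of $(X,B)\in\cS(\Cst)$.
\begin{enumerate}
\item If the center of $E$ contains $x$, then $|G_x|\,A_X(E)\in\ZZ$.
\item Suppose that the germ at $x$ is toric, given by a cone with primitive generators $u,u'$, and that the two toric curves have coefficients $1-\frac1m$ and $1-\frac1{m'}$. Then $|G_x|=|\det(mu,m'u')|$.
\end{enumerate}
\end{lem}
\begin{proof}
The $|G_x|$-th power of the standard volume form on $\CC^2$ is invariant. So $|G_x|(K_X+B)$ is Cartier near $x$, which gives (i). In (ii), the uniformizing map is the toric morphism defined by the sublattice $\ZZ mu+\ZZ m'u'\subset\ZZ^2$.
\end{proof}

We use the following known theorems.

\begin{thm}[\cite{KNS}, see also \cite{Meg,Lan}]\label{thm:BMY}
Every $(X,B)\in\cS(\Cst)$ satisfies $c_1^2\le3c_2$. If equality holds, then the klt locus of $(X,B)$ is, as an orbifold, the quotient of the ball by a lattice.
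\end{thm}

\begin{thm}[{\cite[Section~9]{Ale94}}]\label{thm:fixedvol}
The pairs in $\cS(\Cst)$ with a fixed value of $c_1^2$ form a bounded family.
\end{thm}

\begin{defn}
A \emph{model} of $(X,B)$ is a smooth projective surface $Z$ with a reduced simple normal crossing divisor $D$ and a birational map $Z\dashrightarrow X$, such that $D$ contains the strict transform of $\supp B$ and all curves contracted by this map.
\end{defn}

\begin{thm}[{\cite[Theorem~7.6]{Ale94}; \cite[Theorem~3.1]{HMX13} with \cite[Theorem~1.3]{HMX14}}]\label{thm:birbdd}
For every $v>0$ there is a projective log smooth family of pairs, over a base of finite type, such that each $(X,B)\in\cS(\Cst)$ with $c_1^2\le v$ has a model among the fibers.
\end{thm}

\bigskip

Let $\sigma\ne0$ be a rational $m$-canonical form, $m\ge1$, and let $E$ be a prime divisor on a birational model. We put
\[
v_E(\sigma)=1+\frac1m\ord_E(\sigma).
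\]
The value of $v_E$ on a product is the average of its values on the factors, weighted by their degrees. The form $\sigma$ belongs to the log canonical ring
\[
R(X,B)=\bigoplus_{m\ge0}H^0(X,\lfloor m(K_X+B)\rfloor)
\]
if and only if $v_E(\sigma)\ge A_X(E)$ for all curves $E\subset X$. In that case, for every divisor $E$ over $X$,
\begin{equation}\label{eq:order}
v_E(\sigma)=A_X(E)+\frac1m\ord_E(\divi\sigma+mB).
\end{equation}
Hence $A_X(E)$ is the minimum of $v_E$ on $R(X,B)$. It is attained on a basis of any base point free system $|m(K_X+B)|$.

Let $(Z,D=\sum D_j)$ be a model. A \emph{toroidal blow-up} of it is a sequence of blow-ups at nodes of $D$ and of its total transforms. The divisors obtained in this way over a node $p$ are the monomial divisors $E_u$, where $u\in\ZZ^2_{>0}$ is primitive. These and the $D_j$ are the \emph{toroidal divisors}. Any other divisor has log discrepancy at least $1$ with respect to $(Z,D)$.

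In local coordinates at $p$, a form $\sigma\in R(Z,D)$ of degree $m$ can be written as
\[
\sigma=\sum_{\alpha\in\ZZ^2_{\ge0}} c_\alpha x^{\alpha_1}y^{\alpha_2}\Big(\frac{dx\wedge dy}{xy}\Big)^{m}.
\]
For $w\in\RR^2_{\ge0}$ we put $v_w(\sigma)=\frac1m\min\{\langle w,\alpha\rangle\mid c_\alpha\neq0\}$. This is nondecreasing in $w$, and $v_{ku}=kv_{E_u}$. We extend $A_X$ to the quadrant at $p$ by taking the minimum of $v_w$ on $R(X,B)$. It is then the minimum of finitely many linear forms with nonnegative coefficients. In particular, it is concave.

For a divisor $E$ over $X$, define $m(E)\in\NN\cup\{\infty\}$ by $1/m(E)=A_X(E)$ if $E$ is a curve on $X$, and by $m(E)=\infty$ otherwise. For a node $p$ of $D$, put
\[
I_p(X,B)=\{w\in\ZZ^2_{>0}\mid w\ge m(E_u)\,u\text{ for some primitive }u\in\ZZ^2_{>0}\}.
\]

\begin{lem}\label{lem:ring}
\begin{enumerate}
\item The ring $R(X,B)$ is spanned by the forms $\sigma\in R(Z,D)$ such that $v_{D_j}(\sigma)\ge1/m(D_j)$ for all $j$, and $v_w(\sigma)\ge1$ for all nodes $p$ and all $w\in I_p(X,B)$.
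\item Let $Z''\to Z$ be a toroidal blow-up that extracts every toroidal divisor which is a curve on $X$. Then $Z''\dashrightarrow X$ is a morphism.
\end{enumerate}
\end{lem}
\begin{proof}
The curves on $Z$ outside $D$ are curves on $X$ outside $\supp B$, and $(X,B)$ is log canonical. So $R(X,B)\subset R(Z,D)$. For $\sigma\in R(Z,D)$ and a curve $E\subset X$ that is not toroidal, the condition $v_E(\sigma)\ge A_X(E)$ holds automatically, because $v_E(\sigma)\ge1$. The conditions for the toroidal curves on $X$ are equivalent to those listed in (i).

For (ii), give each component $E$ of the total transform of $D$ on $Z''$ the coefficient $1-1/m(E)$. By (i), the resulting log smooth pair has log canonical ring $R(X,B)$. The map from a log canonical surface to its log canonical model is a morphism.
\end{proof}

The last lemma is a variant of Jarn\'ik's count of lattice points on a convex curve \cite{Jar}.

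\begin{lem}\label{lem:polygon}
Let $P\subset\RR^2_{\ge0}$ be a convex polygonal region with $P+\RR^2_{\ge0}=P$, and let $r\ge1$. Consider the bounded edges $[w,w']$ of $P$ such that $w,w'\in\ZZ^2$ and $|w|,|w'|\ge r$. Then
\[
\sum_{[w,w']}\frac1{|\det(w,w')|}\le 10\,r^{-1/3}.
\]
\end{lem}
\begin{proof}
A bounded edge of $P$ is neither horizontal nor vertical. So we can write $w'=(x,y)$ and $w=(x-a,y+b)$ with integers $a,b\ge1$. Then
\[
|\det(w,w')|=bx+ay\ge\max\{r,x\}.
\]
By convexity, different edges have different pairs $(a,b)$.

Number the edges with $a\ge b$ from left to right. There are at most $t^2$ pairs with $1\le b\le a\le t$. Hence the right endpoint of the $j$-th edge satisfies
\[
x\ge a_1+\dots+a_j\ge\sum_{i=1}^j\sqrt i\ge\tfrac23\,j^{3/2}.
\]
With $J=\lceil r^{2/3}\rceil$, these edges contribute at most
\[
\frac Jr+\frac32\sum_{j>J}j^{-3/2}\le 2r^{-1/3}+3r^{-1/3}.
\]
The edges with $a<b$ are treated by exchanging the coordinates.
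\end{proof}

\section{Examples of accumulating Chern numbers}\label{sec:ex}

The first example is a toric variant of the construction in \cite[Section~3.2]{AL}, which lowers the volume by blowing up a non-klt center.

\begin{ex}\label{ex:lines}
Let $D\subset\PP^2$ consist of the three coordinate lines and a general fourth line. Then $c_1^2(\PP^2,D)=c_2(\PP^2,D)=1$. Choose primitive vectors $w_1,\dots,w_k\in\ZZ^2_{\ge2}$ that are the consecutive vertices of a region $P$ as in Lemma~\ref{lem:polygon}. Let $X\to\PP^2$ be the toric morphism extracting exactly the divisors $E_{w_i}$ over one torus fixed point, and let $B$ be the strict transform of $D$.

The pair $(X,B)$ is log canonical. The divisor $K_X+B$ is the pull-back of a line minus $\sum E_{w_i}$. Its polygon is the standard triangle cut by the inequalities $\langle w_i,\alpha\rangle\ge1$. This polygon has $k+3$ edges, so $K_X+B$ is ample. The complement $X\setminus B$ is the disjoint union of $\PP^2\setminus D$, of $k$ copies of $\CC^*$, and of $k-1$ torus fixed points. Therefore
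\[
c_2(X,B)=1+\sum_{i=1}^{k-1}\frac1{|\det(w_i,w_{i+1})|}.
\]
Here $c_1^2<1$, while $k$ can be arbitrarily large.

For $w_1=(s,s+1)$ and $w_2=(s+1,s)$, with $s\geq 2$, we get
\[
c_1^2=1-\frac2{s(2s+1)},\qquad c_2=1+\frac1{2s+1}.
\]
For the single vector $w_1=(s,s+1)$ we get $c_1^2=1-\frac1{s(s+1)}$ and $c_2=1$. Thus the klt assumption in Theorem~\ref{thm:main}(iii) is necessary.
\end{ex}

\begin{ex}
Blache \cite{Bla} constructed klt surfaces with ample canonical class whose volumes strictly increase to $1$. Their second Chern numbers are bounded by Theorem~\ref{thm:closed}, and take infinitely many values by Theorem~\ref{thm:main}(iii). By Theorem~\ref{thm:main}(i), these values contain a strictly decreasing sequence. So $\EE(\emptyset)$ does not satisfy the descending chain condition.
\end{ex}

\begin{ex}
Take the product of a curve of genus $2$ with $\PP^1$ marked at three points with coefficients $\frac12$, $\frac23$ and $1-\frac1m$, where $m\ge7$. It has $c_2=\frac13-\frac2m$. So Theorem~\ref{thm:main}(i) fails for $\cC=\Cst$.
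\end{ex}

\section{The limit family}\label{sec:limit}

In this section and the next, we fix a sequence $(X_s,B_s)\in\cS(\cC)$ with bounded $c_1^2$. We pass to subsequences freely, and all statements are meant for $s\gg0$.

\subsection{Construction of the family}

By Theorem~\ref{thm:birbdd}, there are models $(Z_s,D_s)$ which are the fibers of one log smooth family over points $t_s\in T$. Replace $T$ by a minimal closed subset containing $t_s$ for infinitely many $s$. Then $T$ is irreducible, and every dense open subset contains $t_s$ for all $s\gg0$. This property persists if we shrink $T$, or replace it by a connected finite \'etale cover and lift the points $t_s$. Consequently, any construction made on the geometric generic fiber can be spread out and used on all the fibers under consideration.

In particular, we can label the components $D_j$ and the nodes $p$ of $D_s$ independently of $s$. Let $m_{s,j}=m(D_j)$ and $I_{s,p}=I_p(X_s,B_s)$ be the data of Lemma~\ref{lem:ring}.

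We may assume that each sequence $m_{s,j}$ converges in $\NN\cup\{\infty\}$, to a limit $m_j$. By a diagonal argument, we may also assume that the indicator functions of the sets $I_{s,p}$ converge pointwise to that of a set $I_p$. This set is stable under adding $\ZZ^2_{\ge0}$. By Dickson's lemma it is generated by finitely many minimal elements. For $s\gg0$ these are also minimal elements of $I_{s,p}$. So there are integers $r_s\to\infty$ such that
\begin{equation}\label{eq:far}
\begin{gathered}
I_p\subset I_{s,p},\qquad |w|\ge r_s\ \text{ for all }w\in I_{s,p}\setminus I_p,\\
m_{s,j}=m_j\ \text{ if }m_j<\infty,\qquad m_{s,j}\ge r_s\ \text{ if }m_j=\infty.
\end{gathered}
\end{equation}

Let $Z'_s\to Z_s$ be a toroidal blow-up, the same for all $s$, which extracts the divisor $E_u$ for every minimal element $ku$ of every $I_p$. Let $D'_s$ be the reduced total transform of $D_s$. Define a boundary $B'_s\le D'_s$ by giving the coefficient $1-1/m_j$ to $D_j$, the coefficient $1-1/k$ to $E_u$ as above, and the coefficient $1$ to the other exceptional curves. The nonzero coefficients of $B'_s$ lie in $\cC\cup\{1\}$.

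The ring $R(Z'_s,B'_s)$ is cut out in $R(Z_s,D_s)$ by the conditions
\begin{equation}\label{eq:limitring}
v_{D_j}(\sigma)\ge\frac1{m_j},\qquad v_w(\sigma)\ge1\quad(w\in I_p).
\end{equation}
By Lemma~\ref{lem:ring} and \eqref{eq:far}, it contains $R(X_s,B_s)$. So $K_{Z'_s}+B'_s$ is big. Let
\[
h'_s\colon (Z'_s,B'_s)\to(Y_s,\Delta_s)
\]
be the morphism to the log canonical model. Then $(Y_s,\Delta_s)\in\cS(\cC\cup\{1\})$. Let $N_s\subset Y_s$ be the non-klt locus, and put $U_s=Y_s\setminus N_s$.

Apply the minimal model program and abundance to the geometric generic fiber, and spread out the result. This shows that the morphisms $h'_s$ are the fibers of a single morphism over $T$. After shrinking $T$, the pairs $(Y_s,\Delta_s)$ have a simultaneous log resolution, with constant weighted dual graph, genera and coefficients. So they form a bounded family, and their Chern numbers $(v_\infty,e_\infty)$ do not depend on $s$.

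In the same way we obtain an integer $M$, independent of $s$, such that $M(K_{Y_s}+\Delta_s)$ is Cartier and has sections $\sigma_1,\dots,\sigma_n$ whose common zero set is exactly $N_s$. These sections come from the generic fiber.

\subsection{The open embedding}

\begin{lem}\label{lem:product}
Let $\sigma$ be one of the $\sigma_i$, and let $\tau\in R(Y_s,\Delta_s)$ have degree $k\geq 0$. If $l\ge1$ and
\[
\eta:=\frac{lM}{lM+k}\ge\frac M{r_s},
\]
then $\sigma^l\tau\in R(X_s,B_s)$.
\end{lem}
\begin{proof}
We have $v_{D_j}(\sigma)>0$ for every $j$, by \eqref{eq:order}. Indeed, either $A_{Y_s}(D_j)>0$, or the center of $D_j$ lies in $N_s$, where $\sigma$ vanishes. Since $v_{D_j}(\sigma)\in\frac1M\ZZ$, we get $v_{D_j}(\sigma)\ge1/M$. So the power series of $\sigma$ at each node is divisible by $xy$, and $v_w(\sigma)\ge|w|/M$. The values of $v_{D_j}$ and $v_w$ on $\tau$ are nonnegative. Hence
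\[
v_{D_j}(\sigma^l\tau)\ge\frac\eta M\ge\frac1{r_s},\qquad
v_w(\sigma^l\tau)\ge\frac{\eta|w|}M\ge\frac{|w|}{r_s}.
\]
The form $\sigma^l\tau$ also satisfies \eqref{eq:limitring}. By \eqref{eq:far}, it satisfies all the conditions of Lemma~\ref{lem:ring}(i).
\end{proof}

\begin{prop}\label{prop:open}
The birational map $Y_s\dashrightarrow X_s$ restricts to an open embedding $U_s\subset X_s$, and $B_s|_{U_s}=\Delta_s|_{U_s}$. Moreover,
\[
\Big(1-\frac M{r_s}\Big)^2v_\infty\le c_1^2(X_s,B_s)\le v_\infty .
\]
\end{prop}
\begin{proof}
Assume that $r_s>M$. By Lemma~\ref{lem:product}, each $\sigma_i$ lies in $R(X_s,B_s)$, and the inclusion $R(X_s,B_s)\subset R(Y_s,\Delta_s)$ becomes an equality after inverting $\sigma_i$. So the affine open subsets of $X_s$ and $Y_s$ where the section $\sigma_i$ does not vanish are identified. On this subset both boundaries equal $-\frac1M\divi\sigma_i$. These subsets cover $U_s$, which proves the first statement.

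The upper bound for the volume follows from the inclusion of rings. For sufficiently divisible $d$, multiplication by $\sigma_1^{d/r_s}$ embeds the part of $R(Y_s,\Delta_s)$ of degree $(1-M/r_s)d$ into the part of $R(X_s,B_s)$ of degree $d$. This gives the lower bound.
\end{proof}

\section{The Euler number of the filling}\label{sec:fill}

Put $F_s=X_s\setminus U_s$. The function $e$ of the pair $(Y_s,\Delta_s)$ vanishes on $N_s$. So Proposition~\ref{prop:open} gives
\begin{equation}\label{eq:diff}
c_2(X_s,B_s)-e_\infty=\int_{F_s}e\,d\chi,
\end{equation}
where from now on $e$ denotes the function of the pair $(X_s,B_s)$.

\subsection{A common resolution}

Let $N'_s=(h'_s)^{-1}(N_s)$. It has no isolated points. Indeed, where $h'_s$ is an isomorphism, the pair $(Y_s,\Delta_s)$ is log smooth and $N_s=\lfloor\Delta_s\rfloor$. Every component of $N'_s$ either lies in $D'_s$ or is contracted by $h'_s$.

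We may replace $Z'_s$ by a further toroidal blow-up, the same for all $s$. If the new exceptional curves are given the coefficient $1$, this does not change $(Y_s,\Delta_s)$. We use this freedom to arrange the following:
\begin{enumerate}
\item[(a)] A component of $N'_s$ which is not contained in $D'_s$ passes through no node of $D'_s$.
\item[(b)] At a node of $D'_s$ lying on $N'_s$, either both branches are contained in $N'_s$, or $A_{Y_s}$ is positive on both branches.
\end{enumerate}
Any curve not contained in the boundary can be separated from the nodes by toroidal blow-ups, which gives (a). To get (b), blow up every node once more. A new node on $N'_s$ has one exceptional branch $E\subset N'_s$. If the other branch $C$ is not contained in $N'_s$, then $A_{Y_s}(C)>0$, and $A_{Y_s}(E)\ge A_{Y_s}(C)$ by concavity.

Now let $Z''_s\to Z'_s$ be a toroidal blow-up, depending on $s$, as in Lemma~\ref{lem:ring}(ii). Let $D''_s$ be the reduced total transform of $D'_s$. We have morphisms
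\[
g_s\colon Z''_s\to X_s,\qquad h_s\colon Z''_s\to Y_s.
\]
They agree over $U_s$, and $g_s^{-1}(F_s)=h_s^{-1}(N_s)$ by properness. The divisor
\[
\Theta_s=h_s^*(K_{Y_s}+\Delta_s)-g_s^*(K_{X_s}+B_s)=\sum_C\big(A_{X_s}(C)-A_{Y_s}(C)\big)C
\]
is effective, because $R(X_s,B_s)\subset R(Y_s,\Delta_s)$.

\begin{defn}
A curve on $Z''_s$ is \emph{old} if it is the strict transform of a component of $N'_s$. It is \emph{new} if it is exceptional over $Z'_s$ and is not contracted by $g_s$. Let $F_s^{\mathrm{old}}\subset F_s$ be the image of the union of the old curves, and put $F_s^{\mathrm{new}}=F_s\setminus F_s^{\mathrm{old}}$.
\end{defn}

\subsection{The old curves}

\begin{lem}\label{lem:old}
There is a constant $\lambda$, independent of $s$, such that $e(x)\le\lambda/r_s$ for all $x\in F_s^{\mathrm{old}}$.
\end{lem}
\begin{proof}
We may assume that $x$ is a klt point. Let $C$ be an old curve with $x\in g_s(C)$, and let $\theta$ be the coefficient of $C$ in $\Theta_s$.

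We first show that $\theta>0$. Suppose that $\theta=0$. If $h_s$ does not contract $C$, then $A_{X_s}(C)=A_{Y_s}(C)=0$, so $x$ is not klt. Otherwise $h_s(C)$ is a point $y\in N_s$. Every curve $C'\subset h_s^{-1}(y)$ satisfies
\[
\Theta_s\cdot C'=-g_s^*(K_{X_s}+B_s)\cdot C'\le0.
\]
So if $C'$ is not contained in $\supp\Theta_s$, then it is disjoint from $\supp\Theta_s$ and is contracted by $g_s$. The fiber $h_s^{-1}(y)$ is connected and contains $C$. Hence the whole fiber is disjoint from $\supp\Theta_s$ and is contracted to $x$. The log pull-backs of the two pairs then agree near this fiber. Since $y$ is not klt, neither is $x$. In both cases we have a contradiction.

Next we bound $\theta$ from above. Choose $\tau\in R(Y_s,\Delta_s)$ with $v_C(\tau)=A_{Y_s}(C)$. After replacing $\tau$ by a power, we can apply Lemma~\ref{lem:product} with $\eta=M/r_s$. This gives
\[
A_{X_s}(C)\le(1-\eta)A_{Y_s}(C)+\eta\,v_C(\sigma_1),
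\qquad\text{so}\qquad \theta\le\frac M{r_s}\,v_C(\sigma_1).
\]
The numbers $v_C(\sigma_1)$ are bounded independently of $s$, since $\sigma_1$ and $N'_s$ come from the generic fiber.

Finally, $|G_x|A_{X_s}(C)\in\ZZ$ by Lemma~\ref{lem:local}(i), and $MA_{Y_s}(C)\in\ZZ$. So $M|G_x|\theta$ is a positive integer, and
\[
e(x)\le M\theta\le \frac{M^2v_C(\sigma_1)}{r_s}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:old}
One has $\int_{F_s^{\mathrm{old}}}e\,d\chi\to0$. If $\cC$ is finite, this integral is nonnegative. If in addition $(X_s,B_s)$ is klt and $N_s\ne\emptyset$, it is positive.
\end{prop}
\begin{proof}
Consider the union of $D''_s$ and the old curves. Let $C^\circ$ be an old curve $C$ with the singular points of this union removed. The number of old curves, their genera, and the number of removed points do not depend on $s$.

Any curve contracted by $g_s$ which meets $C$ lies in $g_s^{-1}(F_s)$. So it is old or exceptional over $Z'_s$. Also, the strict transform of $B_s$ is supported on $D''_s$. Thus, if $C$ is not contracted, $g_s$ is an isomorphism near $C^\circ$ and $e$ is constant on $g_s(C^\circ)$.

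It follows that $F_s^{\mathrm{old}}$ is a disjoint union of boundedly many points and boundedly many curves of bounded Euler characteristic, on each of which $e$ is constant. The first statement now follows from Lemma~\ref{lem:old}.

Suppose that $\cC$ is finite. Then the positive values of $e$ at general points of curves on $X_s$ are bounded below independently of $s$. By Lemma~\ref{lem:old}, every curve in $F_s^{\mathrm{old}}$ is a component of $\lfloor B_s\rfloor$, on which $e=0$. So the integral is the sum of $1/|G_x|$ over the finitely many klt points of $F_s^{\mathrm{old}}$. If $(X_s,B_s)$ is klt and $N_s\neq\emptyset$, there is at least one such point.
\end{proof}

\subsection{The new curves}

\begin{lem}\label{lem:new}
Let $E=E_u$ be a new curve, lying over a node $p$ of $D_s$. Then $m(E)<\infty$, and the vector $w=m(E)u$ satisfies
\[
A_{Y_s}(w)<A_{X_s}(w)=1,\qquad |w|\ge r_s.
\]
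At the node of $D'_s$ below $E$, both branches are contained in $N'_s$.
\end{lem}
\begin{proof}
The curve $E$ is contracted by $h_s$ but not by $g_s$, so $\Theta_s\cdot E<0$. Hence $E\subset\supp\Theta_s$, that is, $A_{X_s}(E)>A_{Y_s}(E)\ge0$. This gives $m(E)<\infty$ and the first inequality.

We have $w\in I_{s,p}$ by definition. On the other hand, $w\notin I_p$, because $A_{Y_s}\ge1$ on $I_p$ by \eqref{eq:limitring}. So $|w|\ge r_s$ by \eqref{eq:far}.

The node of $D'_s$ below $E$ lies on $N'_s$, since $g_s$ and $h_s$ agree over $U_s$. Suppose that $A_{Y_s}$ is positive on both of its branches. By concavity, $A_{Y_s}(w)\ge c|w|$ on the corresponding cone, with $c>0$ independent of $s$. This contradicts the two inequalities just proved. The last statement therefore follows from (b).
\end{proof}

\begin{prop}\label{prop:new}
Let $\nu$ be the number of nodes of $D_s$. Then
\[
0\le\int_{F_s^{\mathrm{new}}}e\,d\chi\le10\,\nu\,r_s^{-1/3}.
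\]
\end{prop}
\begin{proof}
Consider the chain of curves on $Z''_s$ over a node of $D'_s$ lying on $N'_s$. If it contains no new curve, it is contracted to a point of $F_s^{\mathrm{old}}$.

Otherwise, let $E_1,\dots,E_k$ be its new curves, in order, and let $w_1,\dots,w_k$ be the vectors given by Lemma~\ref{lem:new}. Both ends of the chain are attached to old curves. So the parts of the chain before $E_1$ and after $E_k$ are mapped to points of $F_s^{\mathrm{old}}$. The part between $E_i$ and $E_{i+1}$, which may be a single point, is mapped to a point $x_i$.

By (a), the only curves of $g_s^{-1}(F_s)$ that meet the chain lie in $D''_s$. The fibers of $g_s$ are connected, so the points $x_i$ are distinct and lie outside $F_s^{\mathrm{old}}$. Moreover, $(X_s,B_s)$ is toric at $x_i$, and $g_s$ is an isomorphism near the complement of the two nodes in $E_i$.

Thus the chain contributes to $F_s^{\mathrm{new}}$ the points $x_1,\dots,x_{k-1}$ and $k$ copies of $\CC^*$, on each of which $e$ is constant. By Lemma~\ref{lem:local}(ii), its contribution to the integral is
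\begin{equation}\label{eq:chain}
\sum_{i=1}^{k-1}\frac1{|\det(w_i,w_{i+1})|}.
\end{equation}

Let $p$ be the node of $D_s$ below the chain, and put
\[
P_p=\{w\in\RR^2_{\ge0}\mid A_{X_s}(w)\ge1\}.
\]
This is a region as in Lemma~\ref{lem:polygon}. We claim that each segment $[w_i,w_{i+1}]$ is an edge of $P_p$. Near the chain we have
\[
g_s^*(K_{X_s}+B_s)=K_{Z''_s}+D''_s-\sum_{C\subset D''_s}A_{X_s}(C)\,C.
\]
In particular, $A_{X_s}$ is linear on the cone of each node of $D''_s$ on the chain. Let $E_u$ be a curve of the chain, and let $u_-,u_+$ be the primitive vectors of its two neighbors in $D''_s$. Then $u_-+u_+=-(E_u^2)\,u$ and $(K_{Z''_s}+D''_s)\cdot E_u=0$. So
\[
g_s^*(K_{X_s}+B_s)\cdot E_u=A_{X_s}(u_-+u_+)-A_{X_s}(u_-)-A_{X_s}(u_+).
\]
Hence $A_{X_s}$ is linear across the rays of the contracted curves, and breaks along the rays of the new curves. Since $A_{X_s}(w_i)=1$, the claim follows.

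Different terms of the sums \eqref{eq:chain} over the same node $p$ correspond to different edges of $P_p$. Their endpoints are lattice points with $|w_i|\ge r_s$. Now apply Lemma~\ref{lem:polygon} at each of the $\nu$ nodes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Part (i) and the convergence of $c_1^2$ are Proposition~\ref{prop:open}. The convergence of $c_2$ follows from \eqref{eq:diff} and Propositions~\ref{prop:old} and~\ref{prop:new}. The same statements give $c_2(X_s,B_s)\ge e_\infty$ for finite $\cC$, with strict inequality if $(X_s,B_s)$ is klt and $N_s\neq\emptyset$. If $N_s=\emptyset$, then $U_s=Y_s$ is projective, and so $(X_s,B_s)\simeq(Y_s,\Delta_s)$.
\end{proof}

\section{The chain condition and boundedness}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:BMY}, a sequence in $\cS(\cC)$ with bounded $c_2$ has bounded $c_1^2$. So Theorem~\ref{thm:limit} applies to it.

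(i) Suppose that the numbers $c_2(X_s,B_s)$ are bounded and strictly increasing. Their limit is $e_\infty$, so all of them are less than $e_\infty$. This contradicts Theorem~\ref{thm:limit}(iii).

(ii) An accumulation point is the limit of some sequence $c_2(X_s,B_s)$. By Theorem~\ref{thm:limit}(ii), it equals $e_\infty=c_2(Y_s,\Delta_s)\in\EE(\cC\cup\{1\})$.

(iii) By Theorem~\ref{thm:fixedvol}, it suffices to show that the klt pairs with $c_2=c$ have only finitely many volumes. Suppose that $(X_s,B_s)$ is a sequence of such pairs with pairwise distinct volumes, and pass to a subsequence as in Theorem~\ref{thm:limit}. Then $e_\infty=c$. By Theorem~\ref{thm:limit}(iii), each $(X_s,B_s)$ is isomorphic to $(Y_s,\Delta_s)$. So all the volumes equal $v_\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By Theorem~\ref{thm:limit} with $\cC=\Cst$, every sequence in the set has a subsequence converging to the Chern numbers $(v_\infty,e_\infty)$ of a pair in $\cS(\Cst)$. Since $v_\infty\le v$, the limit belongs to the set.
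\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
Otherwise there is a sequence $(X_s,B_s)$ with $c_1^2\le v$ and $3c_2-c_1^2\to0$, no member of which has an open subset of the required form. Apply Theorem~\ref{thm:limit}. Then $v_\infty=3e_\infty$, so the klt locus of $(Y_s,\Delta_s)$ is a ball quotient by Theorem~\ref{thm:BMY}. By Theorem~\ref{thm:limit}(i) it is an open subset of $(X_s,B_s)$, a contradiction.
\end{proof}

\begin{thebibliography}{HMX14}

\bibitem[AL19]{AL}
Valery Alexeev and Wenfei Liu, \emph{On accumulation points of volumes of log surfaces}, Izv. Math. \textbf{83} (2019), no.~4, 657--675.

\bibitem[Ale94]{Ale94}
Valery Alexeev, \emph{Boundedness and $K^2$ for log surfaces}, Internat. J. Math. \textbf{5} (1994), no.~6, 779--810.

\bibitem[AM04]{AM}
Valery Alexeev and Shigefumi Mori, \emph{Bounding singular surfaces of general type}, Algebra, arithmetic and geometry with applications (West Lafayette, IN, 2000), Springer, Berlin, 2004, pp.~143--174.

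\bibitem[Bla95]{Bla}
Raimund Blache, \emph{An example concerning Alexeev's boundedness results on log surfaces}, Math. Proc. Cambridge Philos. Soc. \textbf{118} (1995), no.~1, 65--69.

\bibitem[HMX13]{HMX13}
Christopher Hacon, James McKernan, and Chenyang Xu, \emph{On the birational automorphisms of varieties of general type}, Ann. of Math. (2) \textbf{177} (2013), no.~3, 1077--1111.

\bibitem[HMX14]{HMX14}
Christopher Hacon, James McKernan, and Chenyang Xu, \emph{ACC for log canonical thresholds}, Ann. of Math. (2) \textbf{180} (2014), no.~2, 523--571.

\bibitem[Jar26]{Jar}
Vojt\v{e}ch Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.

\bibitem[KM98]{KM}
J\'anos Koll\'ar and Shigefumi Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics, vol.~134, Cambridge University Press, 1998.

\bibitem[KNS89]{KNS}
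Ryoichi Kobayashi, Shu Nakamura, and Fumio Sakai, \emph{A numerical characterization of ball quotients for normal surfaces with branch loci}, Proc. Japan Acad. Ser. A Math. Sci. \textbf{65} (1989), no.~7, 238--241.

\bibitem[Kol94]{Kol94}
J\'anos Koll\'ar, \emph{Log surfaces of general type; some conjectures}, Classification of algebraic varieties (L'Aquila, 1992), Contemp. Math., vol.~162, Amer. Math. Soc., 1994, pp.~261--275.

\bibitem[Kol08]{Kol08}
J\'anos Koll\'ar, \emph{Is there a topological Bogomolov--Miyaoka--Yau inequality?}, Pure Appl. Math. Q. \textbf{4} (2008), no.~2, 203--236.

\bibitem[Lan03]{Lan}
Adrian Langer, \emph{Logarithmic orbifold Euler numbers of surfaces with applications}, Proc. London Math. Soc. (3) \textbf{86} (2003), no.~2, 358--396.

\bibitem[LS26]{LS}
Jihao Liu and Weili Shao, \emph{The minimal volume of normal stable surface pairs with reduced boundary containing a zero-dimensional non-klt center}, Preprint (2026), arXiv:2609.27259.

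\bibitem[Meg99]{Meg}
G\'abor Megyesi, \emph{Generalisation of the Bogomolov--Miyaoka--Yau inequality to singular surfaces}, Proc. London Math. Soc. (3) \textbf{78} (1999), no.~2, 241--282.

\bibitem[Thu80]{Thu}
William Thurston, \emph{The geometry and topology of three-manifolds}, Lecture notes, Princeton University, 1980.

\end{thebibliography}

\end{document}
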